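\documentclass[10pt]{amsart}
\usepackage[top=1.3in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HO}{HO}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\mathscr{G}}
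\newcommand{\Ss}{\mathscr{S}}
\newcommand{\U}{\widehat{U}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Fcan}{\mathrm{Fil}^{\mathrm{can}}}
\newcommand{\ser}{[[T^{1/p^\infty}]]}

\begin{document}
\title{$p$-adic nowhere density of Hecke orbits in the $\mu$-ordinary locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The union of all Hecke translates of a proper subvariety of a Shimura variety is conjectured to be nowhere dense in the $p$-adic topology. We prove this on the locus of points with $\mu$-ordinary reduction, for every Shimura variety of Hodge type and every odd prime of hyperspecial level. The subvariety may be defined over $\mathbb{C}_p$, the number of slopes is arbitrary, and Hecke operators at $p$ are included.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Z$ be a proper closed subvariety of the moduli space $\mathscr{A}_g$ of principally polarized abelian varieties, for example the closure of the locus of Jacobians for $g\ge4$. The Hecke translates of $Z$ fill out a dense subset of $\mathscr{A}_g(\mathbb{C})$, even when $Z$ is a point. Over $\mathbb{C}_p$ one expects the opposite: every ball should contain a smaller ball which meets none of them. Each translate is nowhere dense, but there are infinitely many and their degrees are unbounded, so the problem is one of uniformity.

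The question makes sense for any Shimura variety $\Sh=\Sh_{\mathsf K}(G,\mathcal X)$. For $Z\subset\Sh(\mathbb{C}_p)$, let $\HO(Z)$ be the union of the images of $Z$ under the Hecke correspondences attached to all elements of $G(\mathbb{A}_f)$. The following is a folklore conjecture; see the introduction of \cite{Fu2} and the references there.

\begin{conj}\label{conj}
If $Z\subset\Sh_{\mathbb{C}_p}$ is a closed subvariety with $\dim Z<\dim\Sh$, then $\HO(Z)$ is nowhere dense in $\Sh(\mathbb{C}_p)$.
\end{conj}

Suppose now that $(G,\mathcal X)$ is of Hodge type, that $p>2$, and that $\mathsf K=\mathsf K_p\mathsf K^p$ with $\mathsf K_p$ hyperspecial and $\mathsf K^p$ small enough. Put $W=W(\Fpbar)$ and $L=W[1/p]$, and let $\Ss$ be the base change to $W$ of Kisin's integral model \cite{Ki1}. The $\mu$-ordinary locus $S^\mu$ is open and dense in the special fiber of $\Ss$ by \cite{Wo}. We write $\mathcal T^\mu\subset\Sh(\mathbb{C}_p)$ for the open and closed set of points which reduce into $S^\mu$. We prove the following.

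\begin{thm}\label{main}
With these assumptions:
\begin{enumerate}
\item For every closed subvariety $Z\subset\Sh_{\mathbb{C}_p}$ with $\dim Z<\dim\Sh$, the set $\HO(Z)\cap\mathcal T^\mu$ is nowhere dense.
\item Let $\mathcal V$ be a finite-dimensional $L$-vector space of sections of a line bundle on $\Sh_L$. Let $Z_{\mathcal V}$ be the union of the zero loci of all those sections in $\mathcal V$ which do not vanish on any component. Then $\HO(Z_{\mathcal V})\cap\mathcal T^\mu$ is nowhere dense.
\end{enumerate}
\end{thm}

Thus Conjecture \ref{conj} holds over the generic Newton stratum, whether or not the special fiber has ordinary points. We do not prove the whole conjecture: the other Newton strata and the points of bad reduction are not treated.

\subsection{Past results and related work}
Fu \cite{Fu1} proved Conjecture \ref{conj} for Shimura varieties which are globally uniformized by Drinfeld upper half spaces. That proof uses the properness of the group action on the period domain and the quasi-compactness of the subvariety. In \cite{Fu2}, Fu shows that a rigid analytic curve which is not quasi-compact can have a dense orbit. In our situation the action on the period domain is not proper, and we must deal with the intersections of $Z$ with infinitely many open residue discs.

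Maulik and Poonen \cite{MP} proved a result of the same shape for the locus where the Picard number jumps in a family. The existence of $\overline{\Q}$-points of $\mathscr{A}_g$ outside $\HO(Z)$ was studied by Chai--Oort \cite{CO}, Tsimerman \cite{Ts} and Masser--Zannier \cite{MZ}, using global methods. Theorem \ref{main} produces $p$-adically open sets of such points.

The local structure of the $\mu$-ordinary locus was determined by Moonen \cite{Mo} in the PEL case and by Shankar--Zhou \cite{SZ} in the Hodge type case. In general the deformation space is not a formal group, but lies in a cascade, which has several partial group laws given by Baer sums. We use these group laws, together with the slope filtration and the canonical lift of \cite{SZ}. We also use the action of unipotent quasi-isogenies on deformation spaces, which is due to Caraiani--Scholze \cite{CS} and was extended to Hodge type by Kim \cite{Kim}.

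\subsection{Outline of the proof}
A determinant reduces us to a hypersurface $f=0$ defined over $W$, in a power of $\Ss$. The rest of the proof has three steps.
\begin{enumerate}
\item We parametrize periods by the universal cover $\Ht$ of a formal group. The Hecke translates of $f=0$ become the zero sets of a family of functions $F$ on $\Ht$. These are power series with exponents in $\Z[1/p]$, over one field of bounded tame ramification.
\item We show that the valuations of $F$ at sufficiently many points $X+m_s\tau$ of an arithmetic progression in $\Ht$ satisfy a linear relation, with coefficients bounded independently of $F$, $X$ and $\tau$. The reason is that Baer sums recover the whole progression from a bounded number of deformations. Hence all these values come from one Noetherian ring, to which Abhyankar's inequality applies.
\item We choose a point of $\Ht$ by making a sequence of smaller and smaller corrections, each tamely ramified at new large primes. If some $F$ vanishes near this point, then each correction lowers the degree of the dominant terms of $F$ by a large factor. This is incompatible with (2).
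\end{enumerate}
Step (2) is analogous to the fact that a polynomial orbit in a nilmanifold is determined by finitely many of its points; compare \cite{HK}.

\subsection{Organization of the paper}
Section 2 collects what we need about $\mu$-ordinary points and the period map. Sections 3, 4 and 5 carry out the three steps above, and Theorem \ref{main} is deduced in \S 6.

\section{$\mu$-ordinary $p$-divisible groups and their periods}

In this section we fix notation and describe the effect of Hecke correspondences on periods.

\subsection{}
Let $C=\mathbb{C}_p$, viewed as the completion of $\overline L$, with $v(p)=1$. We fix a complete algebraically closed extension $C'$ of $C$ with value group $\R$. Let $\sigma$ be the Frobenius of $L$, and let $\G$ be the $p$-divisible group of the abelian scheme over $\Ss$.

We will need to apply our results to powers of $\Ss$. Therefore, until \S\ref{final}, the triple $(\Ss,\G,G)$ denotes the $n$-th power of a triple as in the introduction, for some $n\geq1$. The facts recalled below all pass to products. Let $d$ be the relative dimension of $\Ss$. We may assume $d>0$.

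The reductive model of $G$ over $\Z_p$ is the stabilizer in $\GL(V)$ of a family of tensors, for a finite free $\Z_p$-module $V$. Choose a Borel pair over $\Z_p$. Let $\mu$ be the dominant cocharacter attached to the Shimura datum, normalized to have weights $0$ and $1$ on $V_W$, and let $\nu$ be the average of its Galois conjugates. Put $D=V\otimes L$ and $\varphi=\sigma\circ\mu(p)$. Let $\X$ be the $p$-divisible group over $\Fpbar$ with contravariant Dieudonn\'e module $(V_W,\varphi)$. The weights of $\nu$ give a decomposition
$$\X=\X_1\times\dots\times\X_\ell$$
into isoclinic groups of decreasing slopes, and we put $\X_{\le i}=\X_1\times\dots\times\X_i$.

The weight one space $\Fcan$ of $\mu$ is the Hodge filtration of the canonical lift $\X^{\mathrm{can}}$ of $\X$ to $W$. Its $G$-orbit $\mathcal F$ in the Grassmannian of $D$ is smooth and projective of dimension $d$. Let $J$ be the group of self-quasi-isogenies of $\X$ which fix the tensors. An element $j\in J$ acts on $D$ by the inverse of the map it induces on Dieudonn\'e modules.

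By definition, $x\in\Ss(\Fpbar)$ lies in $S^\mu$ if the isocrystal of $\G_x$, with its tensors, is isomorphic to $D$. Let $\U_x$ be the completion of $\Ss$ at $x$. We use the following known results.

\begin{prop}\label{known}
Let $x\in S^\mu(\Fpbar)$.
\begin{enumerate}
\item There is an isomorphism $\G_x\cong\X$ respecting the tensors. We fix one for each $x$.
\item The map $\U_x\to\Def(\X)$ to the universal deformation space is a closed immersion. At a point of $\U_x(\Ok_{\overline L})$, the crystalline comparison isomorphism matches the \'etale and crystalline tensors, and the Hodge filtration lies in $\mathcal F$.
\item Over $\U_x$, the group $\G$ has a filtration by $p$-divisible subgroups which lifts $(\X_{\le i})_i$ and whose graded pieces are pulled back from $W$.
\item The group $J$ fixes $\Fcan$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is \cite[Proposition 7.2]{Wo}; see also \cite[Corollary 2.8]{SZ}. For (2) see \cite[\S\S1.5, 2.3]{Ki1} and \cite[\S\S1.1, 1.3]{Ki2}. Part (3) is shown in the proof of \cite[Proposition 4.1]{SZ}, and (4) is contained in \cite[Theorem 3.5]{SZ}.
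\end{proof}

\subsection{}
Let $\mathfrak n\subset\Lie G_L$ be the sum of the negative weight spaces of $\nu$, and let $\mathfrak u$ be the weight $-1$ space of $\mu$. All Galois conjugates of $\mu$ are dominant and minuscule. Hence $\mathfrak n=\mathfrak u\oplus\mathfrak n^0$, where $\mu$ acts trivially on $\mathfrak n^0$. The set $\Omega=\exp(\mathfrak u_C)\Fcan$ is the open cell of $\mathcal F(C)$. It is dense, it is stable under $\exp(\mathfrak n_C)$, and we identify it with $\mathfrak u_C$.

\subsection{}
By a \emph{pair} $(R,I)$ we mean a $W$-algebra $R$ with a finitely generated ideal $I\ni p$ such that $R$ is $I$-adically complete. A deformation of $\X$ over $(R,I)$ is a $p$-divisible group $Y$ over $R$ with an isomorphism $\iota:Y_{R/I}\to\X_{R/I}$. Such deformations correspond to the $R$-points of the formal polydisc $\Def(\X)$ with coordinates in $I$. Every $\Ok_{C'}$-point arises in this way, with $I=(\varpi)$ and $v(\varpi)>0$ small.

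The period map $\pi$ sends $(Y,\iota)\in\Def(\X)(\Ok_C)$ to the Hodge filtration of $Y$, transported to $D_C$ by $\iota$. It comes from an \'etale map of rigid spaces to the Grassmannian \cite[Proposition 5.17]{RZ}.

Let $L_\infty\subset C$ be the completion of the extension of $L$ generated by $\mu_{p^\infty}$ and the torsion points of $\X^{\mathrm{can}}$. It is perfectoid. The Galois group of the extension has an open pro-$p$ subgroup, so the value group of $L_\infty$ lies in $\frac1m\Z[1/p]$ for some $m\ge1$.

\begin{lemma}\label{periods}
Let $x\in S^\mu(\Fpbar)$.
\begin{enumerate}
\item The set $\U_x(\Ok_C)$ is an open subset of $\pi^{-1}(\mathcal F(C))$, and $\pi:\U_x(\Ok_C)\to\mathcal F(C)$ is a local homeomorphism.
\item Let $y\in\U_x(\Ok_{\overline L})$ and $z\in\HO(y)$. Then $z\in\U_{x'}(\Ok_{\overline L})$ for some $x'\in S^\mu(\Fpbar)$, and $\pi(z)\in J\pi(y)$.
\item Every $w\in\U_x(\Ok_C)$ with $\pi(w)=\Fcan$ is defined over $\Ok_{L_\infty}$.
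\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{known}(2), the generic fiber of $\U_x$ is a closed subspace of $\pi^{-1}(\mathcal F)$. Both spaces are smooth of dimension $d$, so the first is a connected component of the second.

(2) The abelian varieties at $y$ and $z$ are related by a quasi-isogeny which respects the \'etale tensors. So the one at $z$ has good reduction, and $z$ is an integral point because $\Ss$ is finite over a product of Siegel moduli spaces. The reduction of the quasi-isogeny respects the crystalline tensors. Hence $x'\in S^\mu(\Fpbar)$, and we obtain $j\in J$ with $\pi(z)=j\pi(y)$.

(3) Write $w=(Y,\iota)$. By Grothendieck--Messing theory, $p^n\iota^{-1}$ lifts to an isogeny $\X^{\mathrm{can}}_{\Ok_C}\to Y$ for some $n$. The point $w$ is determined by $n$ and the kernel, which is the closure of a finite group of torsion points. So $w$ is fixed by every element of $\mathrm{Gal}(\overline L/L)$ which fixes the torsion points, and we apply the Ax--Sen--Tate theorem.
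\end{proof}

\section{Unipotent quasi-isogenies}

In this section we parametrize the open cell $\Omega$, and the points of $\U_x$ above it, by the universal cover of a formal group.

\subsection{}
For an $\Fpbar$-algebra $R$ put
$$\mathfrak t(R)=\bigoplus_{i<i'}\Hom(\X_{i',R},\X_{i,R})[1/p].$$
This is an associative algebra in which any product of $\ell$ elements is zero. By rigidity, it does not change when $R$ is divided by a nilpotent ideal. For a complete field $L\subset K\subset C'$ we write $\mathfrak t(K)=\mathfrak t(\Ok_K/p)$.

\begin{lemma}\label{integral}
Suppose that the nilradical of $R$ is a maximal ideal. Then every $b\in\mathfrak t(R)$ becomes an endomorphism of $\X$ modulo some finitely generated nilpotent ideal.
\end{lemma}

\begin{proof}
Write $b=p^{-n}b'$ with $b'$ an endomorphism. Since the $\X_i$ have distinct slopes, $b'$ vanishes over the residue field. Its restriction to the finite group scheme $\X[p^n]$ therefore vanishes modulo a finitely generated nilpotent ideal. Modulo this ideal, $b'$ is divisible by $p^n$.
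\end{proof}

It follows that the group $1+\mathfrak t(C')$ acts on $\Def(\X)(\Ok_{C'})$ by $g(Y,\iota)=(Y,g\iota)$. For $X\in\mathfrak t(C)$, let $-\theta(X)\in\End(D_C)$ be the map induced by $X$ on the Dieudonn\'e crystal, evaluated on $\Ok_C\to\Ok_C/p$. By the definition of $\pi$,
\begin{equation}\label{equiv}
\pi\big(\exp(jXj^{-1})z\big)=j\exp(\theta X)j^{-1}\,\pi(z)\qquad\text{for } j\in J,\ z\in\Def(\X)(\Ok_C).
\end{equation}

\subsection{}\label{H}
Consider a product $H$ of formal groups over $\mathbb{F}_p$, with coordinates $T_1,\dots,T_d$ adapted to the factors, such that
\begin{equation}\label{frob}
[p^a](T_1,\dots,T_d)=(T_1^{q_1},\dots,T_d^{q_d}).
\end{equation}
Here $a\ge1$, and $q_i>1$ is a power of $p$ depending only on the factor to which $T_i$ belongs. The universal cover $\Ht=\varprojlim_pH$ is $\Spf\mathbb{F}_p\ser$. So for a perfectoid field $K$ we have
$$\Ht(K):=\Ht(\Ok_K/p)=(\mathfrak m_{K^\flat})^d,$$
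with addition given by the group law of $H$. We write this addition as $+$, and give $\Ht(K)$ the topology of $K^\flat$.

\begin{prop}\label{param}
There exist such a group $H$ and a $\Q_p$-linear map $\Ht\to\mathfrak t$ of functors on $\Fpbar$-algebras such that $\theta$ maps $\Ht(C)$ into $\mathfrak n_C$, and the map
$$P:\Ht(C)\to\Omega,\qquad P(X)=\exp(\theta X)\Fcan$$
is continuous, open and surjective.
\end{prop}

\begin{proof}
Let $\mathfrak n_\lambda=\mathfrak u_\lambda\oplus\mathfrak n^0_\lambda$ be the part of $\mathfrak n$ of $\nu$-weight $\lambda<0$. The operator $p\varphi$ is $\sigma$ on $\mathfrak u_\lambda$ and $p\sigma$ on $\mathfrak n_\lambda^0$. Hence the natural lattice in $\mathfrak n_\lambda$, with $p\varphi$ and the filtration given by $\mathfrak n^0_\lambda$, is the covariant filtered Dieudonn\'e module of a $p$-divisible formal group $H'_\lambda$ over $W$. Its special fiber is isoclinic and $\Lie H'_\lambda[1/p]=\mathfrak u_\lambda$.

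By \cite[\S4.1]{CS}, the functor $\mathfrak t$ is the universal cover of a $p$-divisible group whose rational covariant Dieudonn\'e module is the part of $\End(D)$ of negative slope, with Frobenius $p\varphi$. On $\Ok_C/p$-points, this identification is given by the Dieudonn\'e functor. The inclusion of $\mathfrak n_\lambda$ in $\End(D)$ thus gives a map $\Ht'_\lambda\to\mathfrak t$, and up to sign $\theta$ restricts to the quasi-logarithm $\Ht'_\lambda(C)\to\mathfrak n_{\lambda,C}$. By \cite[\S3.2]{SW} the quasi-logarithm is continuous, and its projection to $\mathfrak u_{\lambda,C}$ is the composite
$$l_\lambda:\Ht'_\lambda(C)\to H'_\lambda(\Ok_C)\xrightarrow{\log}\mathfrak u_{\lambda,C}$$
of two open surjections.

The map $\mathfrak n_C\to\Omega=\mathfrak u_C$ given by $\xi\mapsto\exp(\xi)\Fcan$ is polynomial and $\nu$-equivariant, and its linear part is the projection. So for $X=\sum X_\lambda$, the $\lambda$-component of $P(X)$ is $\pm l_\lambda(X_\lambda)$ plus a polynomial in the $\theta X_{\lambda'}$ with $|\lambda'|<|\lambda|$. Solving for the $X_\lambda$ one after another, we see that $P$ is open and surjective on $\prod_\lambda\Ht'_\lambda(C)$.

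Finally, by the Dieudonn\'e--Manin classification, the special fiber of $H'_\lambda$ is isogenous to a formal group over $\mathbb{F}_p$ on which a power of Frobenius equals a power of $p$. Let $H$ be the product of these groups. It has dimension $\dim\mathfrak u=d$, and isogenies induce isomorphisms of universal covers.
\end{proof}

We fix such an $H$, and use the same letter for a point of $\Ht$ and its image in $\mathfrak t$.

\subsection{}
For a complete field $L\subset K\subset C$, let $\Ok_K\ser$ be the $(p,T_1,\dots,T_d)$-adic completion of $\Ok_K[T_1^{1/p^\infty},\dots,T_d^{1/p^\infty}]$. Its elements are the series $F=\sum c_\alpha T^\alpha$, with $\alpha\in\Z[1/p]_{\ge0}^d$, in which only finitely many terms have $v(c_\alpha)+|\alpha|$ below any given bound. Here $|\alpha|=\sum\alpha_i$. The value of $F$ at $\tau\in\Ht(C')$ is $\sum c_\alpha(\tau^\alpha)^\sharp$, and it depends continuously on $\tau$.

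For $r\in\R_{>0}^d$ and $F\ne0$ put
$$v_r(F)=\min_\alpha\big(v(c_\alpha)+\langle\alpha,r\rangle\big),\qquad\Ball(r)=\{\tau\in\Ht(C'):v(\tau_i)\ge r_i\text{ for all }i\}.$$
The finitely many $\alpha$ which attain the minimum are called \emph{dominant} at $r$.

\begin{lemma}\label{gauss}
We have $v(F(\tau))\ge v_r(F)$ for $\tau\in\Ball(r)$. Given finitely many non-zero series, there is a $\tau\in\Ball(r)$ at which equality holds for all of them. If $r\in\Q^d$, we may take $\tau\in\Ht(C)$.
\end{lemma}

\begin{proof}
The inequality is clear. Choose $\tau^0_i$ of valuation $r_i$, and let $\tau_i=\beta_i\tau_i^0$ with $\beta_i\in\Fpbar^\times$. After division by a fixed element of valuation $v_r(F)$, the residue of $F(\tau)$ is a non-zero polynomial in the $\beta_i^{1/p^n}$, for some $n$. So a general $\beta$ gives equality.
\end{proof}

\begin{prop}\label{series}
Let $L\subset K\subset C$ be a perfectoid field. Let $x\in S^\mu(\Fpbar)$, $z\in\U_x(\Ok_K)$, $X_0\in\Ht(K)$ and $j\in J$. There is a morphism $\Spf\Ok_K\ser\to\U_x$ which sends each $\tau\in\Ht(C')$ to $\exp(j(X_0+\tau)j^{-1})z$.
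\end{prop}

\begin{proof}
Let $R=\Ok_K\ser$ and $z=(Y,\iota)$. The functor $\Ht$ has a tautological point $T$ over $R/(p,T_1,\dots,T_d)$. By Lemma \ref{integral}, $g=\exp(j(X_0+T)j^{-1})$ is an automorphism of $\X_{R/I}$ for a finitely generated ideal of definition $I$. We enlarge $I$ so that $\iota$ is defined over $R/I$. Then $(Y_R,g\iota)$ gives a morphism $\Spf R\to\Def(\X)$ with the stated effect on points.

It remains to show that the equations of $\U_x$ pull back to zero. Suppose first that $K=C$ and $X_0=0$. If $\tau\in\Ht(C)$ is close to $0$, its image is close to $z$, and has period in $\mathcal F(C)$ by \eqref{equiv}. So the image lies in $\U_x$ by Lemma \ref{periods}(1). The equations therefore pull back to zero, by Lemma \ref{gauss} applied with $r$ large. This shows that $\exp(jXj^{-1})z\in\U_x(\Ok_{C'})$ for all $X\in\Ht(C')$, and the general case follows from Lemma \ref{gauss} again.
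\end{proof}

\section{Baer sums and valuations}

In this section we prove that the valuations of a function along a polynomial orbit satisfy a bounded linear relation.

\subsection{}
The following is a form of Abhyankar's inequality, in the spirit of Bieri--Groves \cite{BG}.

\begin{lemma}\label{abhyankar}
Let $R$ be a Noetherian ring of dimension at most $e$, and let $f_0,\dots,f_e\in R$. There is a $B\geq1$ with the following property. For every homomorphism $\chi:R\to\Ok_{C'}$ with all $\chi(f_s)\neq0$, there are integers $n_s$, not all zero, such that $|n_s|\le B$ and $\sum_sn_sv(\chi(f_s))=0$.
\end{lemma}

\begin{proof}
Otherwise, choose a homomorphism $\chi_B$ violating the conclusion for each $B$. Together they give a homomorphism $\chi$ from $R$ to a non-principal ultrapower of $\Ok_{C'}$, which is a valuation ring. The resulting valuation on the fraction field of $R/\ker\chi$ dominates a Noetherian local domain of dimension at most $e$. By \cite[Theorem 1]{Ab}, its value group has rational rank at most $e$. So the values of $f_0,\dots,f_e$ satisfy a non-trivial relation with integer coefficients. The same relation holds for infinitely many $\chi_B$, a contradiction.
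\end{proof}

\subsection{}\label{A}
Fix a connected affine open $\Spec A\subset\Ss$ whose special fiber is non-empty, connected and contained in $S^\mu$. Write $\G_0=\G_{A/p}$.

\begin{lemma}
There is a filtration $\G_{\le1}\subset\dots\subset\G_{\le\ell}=\G_0$ by $p$-divisible subgroups which specializes to $(\X_{\le i})_i$ at every closed point.
\end{lemma}

\begin{proof}
Over the fraction field of $A/p$ we have the slope filtration \cite[Corollary 13]{Zi}. Take the schematic closures of its $p^n$-torsion subgroups in $\G_0[p^n]$. This commutes with the flat base change to each completed local ring of $A/p$, where by uniqueness of the slope filtration it gives the filtration of Proposition \ref{known}(3). So the closures are flat and form $p$-divisible subgroups.
\end{proof}

Let $\mathscr H$ be a $p$-divisible group over $A/p$, and let $(R,I)$ be a pair with $R$ an $A$-algebra. A \emph{lift} of $\mathscr H$ over $(R,I)$ is a $p$-divisible group over $R$ whose reduction modulo $I$ is identified with $\mathscr H_{R/I}$. Lifts have no non-trivial automorphisms. We use two standard facts about them.

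First, lifts are represented by the completion $R_{\mathscr H}$ of the symmetric algebra of a finite projective module over the $p$-adic completion $\widehat A$. Indeed, over affine schemes, lifts along a square-zero ideal $I'$ exist and form a torsor under $\Lie\mathscr H\otimes\Lie\mathscr H^\vee\otimes I'$ by \cite[\S4]{Il}. So there is a lift over such an algebra whose Kodaira--Spencer map relative to $\widehat A$ is an isomorphism, and it is universal by induction on the powers of $I$. In particular, the equality of two lifts is a closed condition.

Second, it is a closed condition that a homomorphism over $A/p$ extend to given lifts. This follows from \cite[Proposition 2.9]{RZ}, applied to the unipotent automorphism which the homomorphism defines on the product of its source and target.

A \emph{filtered lift} $Y$ is a lift $Y_{\le i}$ of each $\G_{\le i}$, such that the inclusions $\G_{\le i}\to\G_{\le i+1}$ extend. The extensions are again inclusions of $p$-divisible groups. By the above, filtered lifts are represented by a Noetherian ring of finite dimension.

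\begin{lemma}\label{extend}
For $f\in A$ there is an $\tilde f\in R_{\G_0}$ with the following property. Let $w,z:A\to\Ok_{C'}$ be $W$-algebra homomorphisms which agree modulo $\varpi$, where $0<v(\varpi)\le1$. Regard $\Ok_{C'}$ as an $A$-algebra via $w$, and $\G_z$ as a lift of $\G_0$ over $(\Ok_{C'},(\varpi))$. Then $\tilde f(\G_z)=f(z)$.
\end{lemma}

\begin{proof}
Let $A'$ be the completion of $A\otimes_WA$ along the kernel of the multiplication map to $A/p$, viewed as an $A$-algebra through the first factor. The pullback of $\G$ through the second factor gives a map $R_{\G_0}\to A'$. Modulo $p$, the induced map on the conormal modules of the zero sections is surjective at every closed point, by Proposition \ref{known}(2). Hence $R_{\G_0}\to A'$ is surjective, and we take for $\tilde f$ a preimage of $1\otimes f$.
\end{proof}

\subsection{}
We now introduce the partial group laws, as in \cite[\S2]{Mo} and \cite[\S5]{SZ}. Let $1\le i<\ell$. Two filtered lifts $Y,Y'$ are \emph{$i$-adjacent} if we have equalities of lifts $Y_{\le i'}=Y'_{\le i'}$ for $i'\le i$, and $Y_{\le i'}/Y_{\le i}=Y'_{\le i'}/Y'_{\le i}$ for $i'>i$. This is a closed condition.

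In that case $Y$ and $Y'$ are extensions of the same group $Q$ by the same group $Y_{\le i}$. For $m\in\Z$, let $[Y,Y']_{i,m}$ be the pushout of $Y\times_QY'$ along
$$(1-m,m):Y_{\le i}\times Y_{\le i}\to Y_{\le i}.$$
This is the Baer combination $(1-m)Y+mY'$. The diagonal identifies it with $\G_0$ modulo $I$, and it inherits a filtration from $Y_{\le i}$ and $Q$. So it is a filtered lift, and its formation commutes with base change.

\begin{definition}
Let $\mathcal I=\{(i,n):1\le i<\ell,\ 0\le n<\ell\}$, and let $\mathbf e_{i,n}$ be the standard basis of $\Z^{\mathcal I}$. A \emph{grid} is a family of filtered lifts $(Y_{\mathbf m})_{\mathbf m\in\Z^{\mathcal I}}$ with the following property. For all $\mathbf m$ and $(i,n)$, the lifts $Y_{\mathbf m}$ and $Y_{\mathbf m+\mathbf e_{i,n}}$ are $i$-adjacent, and
$$Y_{\mathbf m+m\mathbf e_{i,n}}=[Y_{\mathbf m},Y_{\mathbf m+\mathbf e_{i,n}}]_{i,m}\qquad\text{for all }m\in\Z.$$
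\end{definition}

\begin{prop}\label{grid}
There is a Noetherian $A$-algebra $R_{\mathrm{gr}}$ of finite dimension, carrying a family of filtered lifts $(\mathcal Y_{\mathbf m})_{\mathbf m\in\Z^{\mathcal I}}$, such that every grid is a pullback of this family.
\end{prop}

\begin{proof}
Number the elements of $\mathcal I$ from $1$ to $k$. Let $R_0$ represent families of filtered lifts indexed by $\{0,1\}^k$. Suppose we have constructed a quotient $R_{b-1}$ of $R_0$, and lifts $\mathcal Y_{\mathbf m}$ over it for $\mathbf m\in\Z^{b-1}\times\{0,1\}^{k-b+1}$. Let $(i,n)$ be the $b$-th element of $\mathcal I$. Define $R_b$ to be the largest quotient of $R_{b-1}$ over which any two of these lifts whose indices differ only in the $b$-th coordinate are $i$-adjacent. Over $R_b$, use the operations $[\ ,\ ]_{i,m}$ to extend the family to $\Z^b\times\{0,1\}^{k-b}$.

A grid defines a homomorphism out of $R_0$. By induction it factors through each $R_b$, and pulls the lifts constructed so far back to the members of the grid. We take $R_{\mathrm{gr}}=R_k$.
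\end{proof}

\subsection{}
We come to the main result of this section.

\begin{thm}\label{relation}
Let $\Lambda\subset A$ be a finitely generated $W$-submodule. There is an $e\ge1$, and for all integers $m_0,\dots,m_e$ there is a $B\geq1$, such that the following holds. Let $f\in\Lambda$, $x\in(\Spec A)(\Fpbar)$, $w\in\U_x(\Ok_{C'})$ and $X,X'\in\mathfrak t(C')$. Suppose that the points
$$z_s=\exp(X+m_sX')w,\qquad0\le s\le e,$$
lie in $\U_x$ and satisfy $f(z_s)\ne0$. Then $\sum_sn_sv(f(z_s))=0$ for some integers $n_s$, not all zero, with $|n_s|\le B$.
\end{thm}

\begin{proof}
Let $h_1,\dots,h_k$ generate $\Lambda$. Put $R=R_{\mathrm{gr}}[c_1,\dots,c_k]$ and $e=\dim R$. Define $\mathbf m_s\in\Z^{\mathcal I}$ to have $(i,n)$-coordinate $m_s^n$, with the convention $0^0=1$. Let $B$ be given by Lemma \ref{abhyankar} for the elements
$$f_s=\sum_bc_b\,\tilde h_b(\mathcal Y_{\mathbf m_s})\in R.$$
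It suffices to find a homomorphism $\chi:R\to\Ok_{C'}$ with $\chi(f_s)=f(z_s)$ for all $s$.

Expanding in powers of $m$ and separating the rows of the block matrix, we can write
$$\exp(X+mX')=1+\sum_{(i,n)\in\mathcal I}m^nb_{i,n}\qquad(m\in\Z),$$
where $b_{i,n}\in\mathfrak t(C')$ kills $\X_{\le i}$ and takes values in $\X_i$. By Lemma \ref{integral}, we may choose $\varpi$ such that, modulo $\varpi$, all the $b_{i,n}$ are endomorphisms of $\X$ and the points $w,z_0,\dots,z_e$ are equal to $x$. Regard $\Ok_{C'}$ as an $A$-algebra via $w$. Then lifts of $\G_0$ over $(\Ok_{C'},(\varpi))$ are the same as deformations of $\X$.

Write $w=(Y,\iota)$. This is a filtered lift by Proposition \ref{known}(3). For $\mathbf m\in\Z^{\mathcal I}$ put
$$g_{\mathbf m}=1+\sum m_{i,n}b_{i,n},\qquad Y_{\mathbf m}=(Y,g_{\mathbf m}\iota).$$
Since $g_{\mathbf m}$ preserves the filtration of $\X$, these are filtered lifts, and $Y_{\mathbf m_s}=z_s$.

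We claim that they form a grid. Fix $\mathbf m$ and $(i,n)$, and let $b=b_{i,n}g_{\mathbf m}^{-1}$. Then $b$ kills $\X_{\le i}$ and takes values in $\X_{\le i}$, and
$$g_{\mathbf m+m\mathbf e_{i,n}}=(1+mb)g_{\mathbf m}.$$
As $1+b$ is the identity on $\X_{\le i}$ and on $\X/\X_{\le i}$, the lifts $Y_{\mathbf m}$ and $Y_{\mathbf m+\mathbf e_{i,n}}$ are $i$-adjacent. They have the same underlying extension $Y$, so the diagonal identifies the underlying group of their Baer combination with $Y$. On the other hand, the identification of the pushout of $\X\times_{\X/\X_{\le i}}\X$ with $\X$ is induced by $(\xi,\xi')\mapsto\xi+m(\xi'-\xi)$. Applying this to $(g_{\mathbf m}\iota,(1+b)g_{\mathbf m}\iota)$, we find that the Baer combination is $(Y,(1+mb)g_{\mathbf m}\iota)$. This proves the claim.

Proposition \ref{grid} now gives a homomorphism $R_{\mathrm{gr}}\to\Ok_{C'}$. We extend it to $R$ by sending the $c_b$ to coefficients which express $f$ in terms of the $h_b$. By Lemma \ref{extend}, it sends $f_s$ to $f(z_s)$.
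\end{proof}

\section{Zeros of power series and tame ramification}

In this section $H$ is any formal group as in \S\ref{H}. We give a criterion for a family of functions on $\Ht$ to have a common zero-free ball inside every open set.

\subsection*{Hypotheses}
Let $\mathcal E$ be a set of functions $\Ht(C')\to\Ok_{C'}$ with the following properties.
\begin{enumerate}
\item[(H1)] Let $K\subset C$ be either $C$ or a finite extension of $L_\infty$. For all $F\in\mathcal E$ and $X\in\Ht(K)$, the function $\tau\mapsto F(X+\tau)$ is given by a non-zero series $F_X\in\Ok_K\ser$.
\item[(H2)] There are $e,B\ge1$ such that the following holds for all $F\in\mathcal E$ and $X,\tau\in\Ht(C')$. If $F(X+p^{as}\tau)\ne0$ for $0\le s\le e$, then
$$\sum_{s=0}^en_s\,v\big(F(X+p^{as}\tau)\big)=0$$
for some integers $n_s$, not all zero, with $|n_s|\le B$.
\end{enumerate}

\begin{thm}\label{zeros}
The set of $X\in\Ht(C)$ at which some $F\in\mathcal E$ vanishes is nowhere dense.
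\end{thm}

\subsection{}
Call $r\in\R_{>0}^d$ \emph{balanced} if $r_i<2r_{i'}$ whenever $T_i$ and $T_{i'}$ belong to the same factor of $H$. In that case $\Ball(r)$ is a subgroup of $\Ht(C')$. So by Lemma \ref{gauss},
\begin{equation}\label{recenter}
v_r(F_X)=v_r(F_{X'})\qquad\text{if $r$ is balanced and }X-X'\in\Ball(r).
\end{equation}
Write $\mathbf 1=(1,\dots,1)$. The next lemma describes the effect of one tamely ramified correction.

\begin{lemma}\label{drop}
Let $N_1,\dots,N_d\ge N$ be distinct primes different from $p$. Let $r\in\Q^d$ be balanced, with $r_i$ of denominator exactly $N_i$. Let $K\subset C$ be a complete extension of $L$ whose value group lies in $\Z_{(N_i)}$ for all $i$, and let $0\ne F\in\Ok_K\ser$. Let $M$ be the maximum of $|\alpha|$ over the exponents of $F$ which are dominant at $r$, and let $\delta\in\Ht(C)$ satisfy $v(\delta_i)=r_i$ for all $i$. Then for every sufficiently small $\epsilon>0$ there is a $\tau\in\Ball(r+\epsilon\mathbf 1)$ with
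$$v(F(\delta+\tau))\le v_r(F)+\epsilon M/N.$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of dominant exponents, and choose $n$ with $p^n\Sigma\subset\Z^d$. For $\alpha,\alpha'\in\Sigma$, the number $\langle\alpha-\alpha',r\rangle$ lies in the value group of $K$. Among the $r_{i'}$, only $r_i$ has a denominator divisible by $N_i$. Therefore
\begin{equation}\label{cong}
p^n\alpha_i\equiv p^n\alpha'_i\pmod{N_i}.
\end{equation}
Choose $\gamma\in C$ of valuation $v_r(F)$. For $\alpha\in\Sigma$, let $\beta_\alpha\in\Fpbar^\times$ be the residue of $c_\alpha(\delta^\alpha)^\sharp/\gamma$, and put
$$Q(u)=\sum_{\alpha\in\Sigma}\beta_\alpha\prod_i(1+u_i)^{\alpha_i}\in\Fpbar[u_1^{1/p^n},\dots,u_d^{1/p^n}].$$
Let $S_i=1+u_i^{1/p^n}$. By \eqref{cong}, $Q$ is a monomial in the $S_i$ times $Q_1(S_1^{N_1},\dots,S_d^{N_d})$, where $Q_1$ is a non-zero polynomial of degree at most $p^nM/N$. The map $(S_i)\mapsto(S_i^{N_i})$ is \'etale at $(1,\dots,1)$. So, as a polynomial in the $S_i$, the order of $Q$ at this point is at most $\deg Q_1$. In other words, the lowest homogeneous part of $Q(u)$ has degree $\omega\le M/N$ in $u$.

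Take $\tau_i=\delta_iu_i$, with $u_i\in C'^\flat$ of valuation $\epsilon$. Since $r$ is balanced, the $i$-th coordinate of $\delta+\tau$ is $\delta_i(1+u_i+\eta_i)$, where $v(\eta_i)$ has a positive lower bound independent of $u$. Recall that $\sharp$ is multiplicative, and additive modulo $p$. Moreover, the non-dominant terms of $F$ have valuation bounded away from $v_r(F)$ on $\Ball(r)$. Hence there is a $c>0$, independent of $\epsilon$ and $u$, such that
$$v\big(\gamma^{-1}F(\delta+\tau)-Q(u)^\sharp\big)\ge c.$$
As in Lemma \ref{gauss}, we can choose $u$ with $v(Q(u))=\epsilon\omega$. If $\epsilon\omega<c$, then $v(F(\delta+\tau))=v_r(F)+\epsilon\omega$.
\end{proof}

\subsection{}
We now construct the zero-free balls.

\begin{proof}[Proof of Theorem \ref{zeros}]
Let $\mathcal U\subset\Ht(C)$ be a non-empty open set. The tilts of the finite extensions of $L_\infty$ have dense union in $C^\flat$, by \cite[Theorem 3.7]{Sch}. So there is such an extension $K_0$ and a point $X_0\in\mathcal U\cap\Ht(K_0)$. Choose an irrational number $t>3$ such that all $C$-points of $X_0+\Ball(t\mathbf 1)$ lie in $\mathcal U$. Put
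$$q=\max_iq_i,\qquad\kappa=3q^e,\qquad N=3Bq^e\kappa^2,\qquad\rho^{(s)}=(q_1^st,\dots,q_d^st)\quad(0\le s\le e).$$

\emph{Step 1: choice of the ball.} The value group of $K_0$ lies in $\frac1m\Z[1/p]$ for some $m$. For $1\le s\le e$ and $1\le i\le d$, choose distinct primes $N_{s,i}\ge N$ not dividing $pm$, and rational numbers $r_i^{(s)}$ of denominator exactly $N_{s,i}$, with
$$\tfrac43\rho_i^{(s-1)}\le r_i^{(s)}\le\tfrac53\rho_i^{(s-1)}.$$
All the $\rho^{(s)}$ and $r^{(s)}$ are balanced. Since $q_i\ge3$, the sequence $\rho^{(0)},r^{(1)},\rho^{(1)},\dots,r^{(e)},\rho^{(e)}$ increases in every coordinate.

Choose $\varpi\in K_0^\flat$ of valuation $1$. Define $K_s$ and $X_s\in\Ht(K_s)$ inductively by
$$K_s^\flat=K_{s-1}^\flat(\varpi^{1/N_{s,1}},\dots,\varpi^{1/N_{s,d}}),\qquad\delta^{(s)}_i=\varpi^{r_i^{(s)}},\qquad X_s=X_{s-1}+\delta^{(s)}.$$
The degree of $K_s/K_{s-1}$ divides $\prod_iN_{s,i}$. Hence the value group of $K_{s-1}$ lies in $\Z_{(N_{s,i})}$ for every $i$.

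The $C$-points of $X_e+\Ball(\rho^{(e)})$ form a non-empty open subset of $\mathcal U$. We will show that no member of $\mathcal E$ has a zero there. Suppose that $F\in\mathcal E$ vanishes at such a point $X$. Note that $X-X_s\in\Ball(\rho^{(s)})$ and $X-X_{s-1}\in\Ball(r^{(s)})$. Put $\psi(r)=v_r(F_X)$, and let $\alpha^{(s)}$ be an exponent of $F_X$ which is dominant at $\rho^{(s)}$. Since $F_X$ has no constant term, $\alpha^{(s)}\ne0$.

\emph{Step 2: the dominant exponents decrease rapidly.} We claim that
\begin{equation}\label{decay}
|\alpha^{(s)}|\le\kappa^2|\alpha^{(s-1)}|/N\qquad(1\le s\le e).
\end{equation}
Write $r=r^{(s)}$, and let $\alpha$ be an exponent of $F_{X_{s-1}}$ which is dominant at $r$. By \eqref{recenter}, the function $\psi$ can be computed from either $F_X$ or $F_{X_{s-1}}$ at both $r$ and $\rho^{(s-1)}$. Hence
$$\langle\alpha,r-\rho^{(s-1)}\rangle\le\psi(r)-\psi(\rho^{(s-1)})\le\langle\alpha^{(s-1)},r-\rho^{(s-1)}\rangle.$$
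The coordinates of $r-\rho^{(s-1)}$ lie between $t/3$ and $q^et$, so $|\alpha|\le\kappa|\alpha^{(s-1)}|$.

Apply Lemma \ref{drop} to $F_{X_{s-1}}$ and $\delta^{(s)}$. We take $\epsilon<t/3$, so that $r'=r+\epsilon\mathbf 1$ is balanced and $r'\le2\rho^{(s-1)}$. By Lemma \ref{gauss} and \eqref{recenter}, we get
$$\psi(r')=v_{r'}(F_{X_s})\le\psi(r)+\epsilon\kappa|\alpha^{(s-1)}|/N.$$
Let $\alpha'$ be an exponent of $F_X$ which is dominant at $r'$. Then $\epsilon|\alpha'|\le\psi(r')-\psi(r)$, and so $|\alpha'|\le\kappa|\alpha^{(s-1)}|/N$. Finally,
$$\langle\alpha^{(s)},\rho^{(s)}-r'\rangle\le\psi(\rho^{(s)})-\psi(r')\le\langle\alpha',\rho^{(s)}-r'\rangle,$$
and the coordinates of $\rho^{(s)}-r'$ lie between $t$ and $q^et$. Thus $|\alpha^{(s)}|\le\kappa|\alpha'|$, which proves \eqref{decay}.

\emph{Step 3: the contradiction.} By \eqref{frob}, the series $F_X(p^{as}T)$ is obtained from $F_X$ by replacing $T_i$ with $T_i^{q_i^s}$. Applying Lemma \ref{gauss} to these $e+1$ series at $t\mathbf 1$, we find a $\tau\in\Ht(C')$ such that, for $0\le s\le e$,
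$$v\big(F(X+p^{as}\tau)\big)=\psi(\rho^{(s)})\in\Q+\lambda_st,\qquad\text{where }\lambda_s=\sum_iq_i^s\alpha_i^{(s)}\in\Q_{>0}.$$
Here we used that the coefficients of $F_X$ lie in $C$. Since $t$ is irrational, (H2) gives $\sum n_s\lambda_s=0$ with integers $|n_s|\le B$, not all zero.

On the other hand $|\alpha^{(s)}|\le\lambda_s\le q^e|\alpha^{(s)}|$, so \eqref{decay} gives $\lambda_s\le\lambda_{s-1}/3B$. If $s$ is the least index with $n_s\ne0$, then
$$\lambda_s\le B\sum_{s'>s}\lambda_{s'}\le\frac B{3B-1}\lambda_s<\lambda_s.$$
This is absurd.
\end{proof}

\section{Applications to Shimura varieties}

\subsection{}
We first treat hypersurfaces defined over $W$. Recall that $\Ss$ may be a power of an integral model.

\begin{thm}\label{rational}
Let $A$ be as in \S\ref{A}, and let $\Lambda\subset A$ be a finitely generated $W$-submodule. Let $Z_\Lambda$ be the set of $z\in(\Spec A)(\Ok_C)$ at which some non-zero $f\in\Lambda$ vanishes. Then $\HO(Z_\Lambda)\cap\mathcal T^\mu$ is nowhere dense.
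\end{thm}

\begin{proof}
Let $\mathcal E$ be the set of all functions
$$F(X)=f\big(\exp(jXj^{-1})w\big),\qquad X\in\Ht(C'),$$
where $0\ne f\in\Lambda$, $j\in J$, $x\in(\Spec A)(\Fpbar)$, and $w\in\U_x(\Ok_C)$ has $\pi(w)=\Fcan$. These are well defined by Proposition \ref{series}.

We check the hypotheses of \S5. The point $w$ is defined over $L_\infty$ by Lemma \ref{periods}(3). So Proposition \ref{series} shows that $F_X\in\Ok_K\ser$ for $K$ and $X$ as in (H1). The map $X\mapsto\exp(jXj^{-1})w$ from $\Ht(C)$ to $\U_x(\Ok_C)$ is continuous. By \eqref{equiv} and Proposition \ref{known}(4), its composite with the local homeomorphism $\pi$ is the open map $X\mapsto jP(X)$. So its image is open. As $A\otimes_WC$ is a domain, $f$ does not vanish identically on this image, and (H1) follows. Hypothesis (H2) is Theorem \ref{relation} with $m_s=p^{as}$, applied to $jXj^{-1}$ and $j\tau j^{-1}$.

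Now let $\mathcal U$ be a non-empty open subset of $\U_x(\Ok_C)$, where $x\in S^\mu(\Fpbar)$ is arbitrary. Then $P^{-1}(\pi(\mathcal U)\cap\Omega)$ is open and non-empty. By Theorem \ref{zeros}, it contains a non-empty open set $\mathcal W$ on which no member of $\mathcal E$ has a zero. Since $P$ is open,
$$\mathcal U'=\mathcal U\cap\pi^{-1}(P(\mathcal W))$$
is open and non-empty. We claim that it does not meet $\HO(Z_\Lambda)$.

Suppose that $y\in\mathcal U'$ and $z\in(\Spec A)(\Ok_C)$ are related by a Hecke correspondence, and that $f(z)=0$ with $0\ne f\in\Lambda$. The equation $f(z)=0$ cuts out a subvariety of the correspondence which is defined over $L$, so its $\overline L$-points are dense in its $C$-points. We may therefore assume that $y$ and $z$ are defined over $\overline L$.

By Lemma \ref{periods}(2) we have $\pi(z)=j\pi(y)$ for some $j\in J$, and $\pi(y)=P(X)$ for some $X\in\mathcal W$. Put $w=\exp(-jXj^{-1})z$. By Proposition \ref{series}, $w$ lies in the same residue disc of $\Ss$ as $z$. By \eqref{equiv} and Proposition \ref{known}(4),
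$$\pi(w)=j\exp(-\theta X)P(X)=j\Fcan=\Fcan.$$
So $(f,j,w)$ defines a member $F$ of $\mathcal E$, and $F(X)=f(z)=0$. This contradicts the choice of $\mathcal W$.
\end{proof}

\subsection{}\label{final}
We return to the notation of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{periods}(2) and the density of $\overline L$-points on Hecke correspondences, the open and closed set $\mathcal T^\mu$ is Hecke stable. It is the union of finitely many sets $(\Spec A)(\Ok_C)$ with $A$ as in \S\ref{A}, and a finite union of nowhere dense sets is nowhere dense. So we may replace $Z$ or $Z_{\mathcal V}$ by its intersection with one such set.

For (2), the line bundle extends to the regular scheme $\Ss$, and we choose the affine opens so that it is trivial on each. The restriction of $\mathcal V$ is then $\Lambda[1/p]$ for a finitely generated $W$-submodule $\Lambda\subset A$, and Theorem \ref{rational} applies.

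For (1), let $Z_A=Z(C)\cap(\Spec A)(\Ok_C)$. Choose a non-zero element of $A\otimes_WC$ which vanishes on $Z$. Write it as $\sum_{i=1}^nc_ih_i$, with $c_i\in C^\times$ and with $h_1,\dots,h_n\in A$ linearly independent over $L$. The function
$$f(z_1,\dots,z_n)=\det\big(h_i(z_{i'})\big)_{1\le i,i'\le n}$$
is a non-zero element of $A^{\otimes n}$, and it vanishes on $Z_A^n$. Apply Theorem \ref{rational} to $\Spec A^{\otimes n}\subset\Ss^n$, the module $\Lambda=Wf$ and the group $G^n$. We find that
$$(\HO(Z_A)\cap\mathcal T^\mu)^n=\HO(Z_A^n)\cap(\mathcal T^\mu)^n$$
is nowhere dense in $\Sh(C)^n$. Hence $\HO(Z_A)\cap\mathcal T^\mu$ is nowhere dense in $\Sh(C)$.
\end{proof}

\end{document}
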